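\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bE}{\overline{\mathbb{E}}}
\newcommand{\bP}{\overline{\mathbb{P}}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ind}[1]{\mathbf{1}_{\{#1\}}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\qed}{\hfill$\square$}
\newtheorem{theorem}{Theorem}

\title{Darcy's law for multi-species tissue growth\\ from a lattice model with cell pushing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Mechanical models of tissue growth rest on three postulates. There is a pressure, it inhibits
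proliferation, and all cell populations move down its gradient without diffusing into each other.
We derive these postulates, for a confluent tissue in any dimension $d\geq2$, from a lattice model
which contains no pressure. Each site holds at most one cell, and a cell which moves or divides
pushes the row of cells in front of it to the first vacancy.

We prove that the densities converge to the unique solution of the incompressible multi-species
Darcy system. The pressure is the square of the mean distance to a vacancy, and the growth laws are
explicit. The initial densities may be discontinuous or segregated. The motility and the range of
pushing both tend to infinity, with no relation between them. The proof uses a sharp entropy balance
for the vacancies together with a sparse sample of the cells.
\end{abstract}

\section*{Introduction}

A tissue made of $K$ cell populations, for instance a tumor and its host, is commonly described by
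the system
\begin{equation}\label{eq1}
\p_t n_j-\dv[n_j\nabla p]=\sum_{i=1}^K n_i\,G_{ij}(p),\qquad j=1,\dots,K .
\end{equation}
It is closed either by a law of state such as $p=(\sum n_j)^\gamma$ or by a constraint of
incompressibility \cite{ByDr,PQV}. Gwiazda, Perthame and \'Swierczewska-Gwiazda \cite{GPS}
constructed weak solutions in every dimension by proving compactness of $\nabla p$, without any
compactness of the densities. General reaction terms, the incompressible limit and the Lagrangian
structure have been treated since \cite{BPPS,LX,David,Jacobs}. There are recent results for different
mobilities or drifts \cite{Elbar,MM}. The incompressible system for a tissue that fills the domain is
the basic model of competition through the homeostatic pressure \cite{Basan}.

Much less is known about why \eqref{eq1} should hold. Byrne and Drasdo \cite{ByDr} supported the model
by comparison with simulations of individual cells, and formal derivations are given in
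\cite{MP,CLM,LMP}. Rigorous derivations of related equations in several dimensions
\cite{Oel,CDJ,DHHP} use mean field or moderate interactions. There, each cell interacts with a large
number of others, and its drift is the gradient of a smoothed density from the start. With one
particle per site, internal aggregation leads to Stefan and Hele-Shaw problems for a single
population \cite{GQ,LP}, while the exclusion process with several colors leads to equations with
self-diffusion \cite{Quastel}. To our knowledge, \eqref{eq1} has not been derived in dimension
$d\geq2$ from a model with volume exclusion. This is the purpose of the present paper.

\medskip

We use a variant of the cellular automata in which a dividing cell pushes its neighbors toward a free
site \cite{Drasdo}. Let $d\geq2$ and $\T_N=(\Z/N\Z)^d$. A configuration is a map
$\eta:\T_N\to\{0,1,\dots,K\}$. The site $x$ holds a cell of type $i$ if $\eta(x)=i\geq1$, and
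$\omega=\{x:\eta(x)=0\}$ is the set of vacancies. For a direction $e\in\{\pm e_1,\dots,\pm e_d\}$ we set
\[
L_e(x)=\min\{1\leq j<N:\ x+je\in\omega\},
\]
with $L_e(x)=N$ if there is no such $j$. If $x$ holds a cell and $L=L_e(x)<N$, the \emph{push}
$\eta\mapsto\eta^{x,e}$ translates by $e$ the cells at $x,x+e,\dots,x+(L-1)e$ and leaves $x$ vacant.
The Markov process $\eta_t$ has three kinds of transitions, for a cell of type $i$ at $x$.
\begin{itemize}
\item \emph{Motion.} In each direction $e$, the push occurs at rate $D$.
\item \emph{Division.} In each direction $e$, at rate $\frac1{2d}\,b_{ij}(L_e(x)/\ell)$, the push
occurs and a new cell of type $j$ is placed at $x$.
\item \emph{Death.} At rate $\delta_i$, the site $x$ becomes vacant.
\end{itemize}
We assume that the functions $b_{ij}:[0,\infty)\to[0,\infty)$ are nonincreasing and compactly
supported, and that
\begin{equation}\label{as1}
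0<\delta_i<b_i(0^+),\qquad b_i:=\sum_j b_{ij}.
\end{equation}
Thus a cell cannot divide when it would have to push many more than $\ell$ cells, and division
prevails over death when there is room. The scaling is
\begin{equation}\label{as2}
\ell\to\infty,\qquad D\to\infty,\qquad N=\ell\sqrt D .
\end{equation}
The last relation only fixes the macroscopic unit of length, and $\ell$ and $D$ may diverge at
arbitrary speeds.

We identify functions on $\T_N$ with piecewise constant functions on the unit torus $\T^d$. The
empirical densities are $n^N_i(t)=\ind{\eta_t=i}$ for $i\geq2$ and $n_1^N=1-\sum_{i\geq2}n_i^N$. The
vacancies, which will be rare, are thus counted with the first type, and $n^N(t)$ belongs to
\[
\cK=\Big\{m\in L^\infty(\T^d)^K:\ m_i\geq0,\ \sum_i m_i=1\Big\}.
\]
This set is compact for the norm $\|m\|_{-1}^2=\sum_i\int m_i(1-\Delta)^{-1}m_i$, which metrizes weak
convergence on it. A Bernoulli set of density $q$ contains each site independently with probability
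$q$. We assume that, for some $n^0\in\cK$ and $a>0$,
\begin{equation}\label{as3}
\begin{gathered}
\E\|n^N(0)-n^0\|_{-1}^2\to0,\qquad \E|\omega_0|=o(N^d/\log\ell),\\
\omega_0\ \text{contains a Bernoulli set of density }a/\ell .
\end{gathered}
\end{equation}
The second condition says that the tissue is confluent, and the third is an upper bound on the
initial pressure. Every $n^0\in\cK$ is attained, for instance with independent sites.

The macroscopic growth laws turn out to be
\begin{equation}\label{defG}
G_{ij}(p)=\int_0^\infty b_{ij}(s\sqrt p)\,e^{-s}\,ds-\delta_i\ind{i=j},\qquad G_i:=\sum_jG_{ij}.
\end{equation}
Each $G_i$ is decreasing and has a single zero $P_i>0$, the homeostatic pressure of type $i$. For
example, $b_i=\beta_i\mathbf 1_{[0,\lambda_i]}$ gives
$G_i(p)=\beta_i(1-e^{-\lambda_i/\sqrt p})-\delta_i$. For $m\in\cK$, let $p[m]$ be the positive solution of
\begin{equation}\label{eqp}
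-\Delta p=\sum_i m_i\,G_i(p)\quad\text{in }\T^d .
\end{equation}
This is the sum of the equations \eqref{eq1} under the constraint $\sum n_j=1$, and its properties are
recalled in the Appendix. We write $p^N=p[n^N]$ and $w^N=(p^N)^{-1/2}$.

We fix an arbitrary $T>0$. The symbols $\bP$ and $\bE$ denote probability and expectation when, in
addition, $t\in[0,T]$ and $x\in\T_N$ are chosen uniformly at random. We denote by $\av F(x)$ the
average of $F$ over the cube centered at $x$ with side $h_N$. Here $h_N$ is any sequence of odd
integers such that $\max(\ell,N/\ell)\ll h_N\ll N$.

\begin{theorem}[A priori estimates]\label{th:estimates}
Assume \eqref{as1}--\eqref{as3}. There are constants $c,C>0$ such that, for $N$ large, for all $x$,
$e$ and for $0\leq t'\leq t\leq T$,
\begin{equation}\label{est1}
\PP\big(L_e(x)>s\ell\ \text{at time }t\big)\leq Ce^{-cs}\quad(s>0),\qquad
\E|\omega_t|\leq \frac{CN^d}{\log\ell},
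\end{equation}
\begin{equation}\label{est2}
\bP\big(L_e(x)\leq s\ell\big)\leq\frac C{|\log s|}+\frac C{\log\ell}\quad(0<s<1),
\end{equation}
\begin{equation}\label{est3}
\E\Big|\int\big(n_i^N(t)-n_i^N(t')\big)\phi\Big|\leq C\|\phi\|_{C^1}\Big(\sqrt{t-t'}+\frac1N\Big).
\end{equation}
\end{theorem}

The distance to the next vacancy therefore adjusts itself to the order $\ell$. Our second result
describes its law and identifies the pressure. For a function $g$ of two variables, we set
$\bar g(w)=\int_0^\infty\!\!\int_0^\infty g(s,s')\,w^2e^{-w(s+s')}ds\,ds'$. We call $g$
\emph{admissible} if it is continuous with polynomial growth, or if it is one of the functions
$b_{ij}(s)$.

\begin{theorem}[Pressure and local equilibrium]\label{th:pressure}
Assume \eqref{as1}--\eqref{as3}. For every type $i$, direction $e$ and admissible $g$,
\begin{equation}\label{loceq}
\bE\,\Big|\Big\langle\ind{\eta=i}\Big[g\Big(\frac{L_e}\ell,\frac{L_{-e}}\ell\Big)-\bar g(w^N)\Big]\Big\rangle\Big|\to0 .
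\end{equation}
In particular, $(\av{L_e}/\ell)^2-p^N\to0$ in $\bP$-probability.
\end{theorem}

Our main result is that the cells are transported by the gradient of this pressure.

\begin{theorem}[Hydrodynamic limit]\label{th:limit}
Assume \eqref{as1}--\eqref{as3}. There is a unique $n\in C([0,\infty);\cK)$ with $n(0)=n^0$ which
solves \eqref{eq1} in the sense of distributions, with the growth laws \eqref{defG} and $p=p[n]$. For
every $t\geq0$,
\[
\E\|n^N(t)-n(t)\|_{-1}^2\to0,\qquad \E\|p^N(t)-p(t)\|_{C^1}\to0 .
\]
\end{theorem}

No regularity or positivity is required of $n^0$. The theorem thus covers a tumor of arbitrary shape
inside a host tissue, through all changes of topology of the interface.

\medskip

The pressure appears through an elementary identity. If $0$ and $m$ are consecutive vacancies on a
row, then
\begin{equation}\label{gradient}
\sum_{j=1}^{m-1}\big[2\phi(j)-\phi(0)-\phi(m)\big]
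=-\sum_{j=1}^{m-1}j(m-j)\big[\phi(j+1)-2\phi(j)+\phi(j-1)\big].
\end{equation}
Hence the total current is the discrete gradient of $-DL_eL_{-e}$. The current of a single type is not
a gradient. The instantaneous drift of a cell is of order $\sqrt D$ in macroscopic units, so a very
small correlation between types and vacancies could change the limit. As in \cite{GPS}, we do not try
to control the oscillations of the densities. We prove that the entropy dissipation is at most
$\int|\nabla p|^2/(2p)$. This is the least value compatible with the sources, and only the Darcy flow
attains it. The entropy of the full configuration cannot serve for this, because the types contribute
to it at leading order. We therefore reveal the types of a random fraction $M/\ell$ of the cells only.
This sample carries negligible entropy, and for $M$ large it still measures the composition of a pushed
row.

Several ingredients are classical. Without types, the motion is a version of the long range exclusion
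process \cite{Liggett} and of Hammersley's process \cite{AD}, whose monotone coupling we use. A
one-dimensional symmetric version was studied in \cite{FIS}. The use of entropy dissipation to obtain
local equilibrium is due to Guo, Papanicolaou and Varadhan \cite{GPV}, and we recognize Poisson
statistics as in the Chen--Stein method \cite{Chen}. Identifying a flux through the case of equality in
a dissipation inequality is in the spirit of \cite{SS,FS}. The last step is Yudovich's argument
\cite{Yud}.

The next three sections contain the proofs of the three theorems. The last section discusses the
limitations of the result.

\section{Proof of Theorem \ref{th:estimates}}\label{sec:est}

We denote by $\cL$ the generator of the process, or of one of the extensions introduced below, and by
$\cL_0$ the part due to motion. The push at $(x,e)$ is undone by the push at $(x+L_e(x)e,-e)$. Thus
$\cL_0$ is symmetric with respect to the counting measure.

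\medskip
\noindent\emph{First step. Comparison with Bernoulli sets.}
For $\e\in(0,1)$ we construct a random set $\xi_t\subset\omega_t$, starting from the Bernoulli set in
\eqref{as3}. Attach a Poisson clock of rate $D$ to each pair $(x,e)$. When it rings, the first point of
$\omega$ in the list $x,x+e,x+2e,\dots$, if there is one, is moved to $x$. This is the effect of motion
on $\omega$, and we apply the same rule to $\xi$. The rule preserves inclusions, because the first point
of the larger set is also the first point of the smaller set whenever it belongs to it.

A vacancy created by a death is added to $\xi$, and a vacancy filled by a division is removed from
$\xi$. In addition, each point of $\xi$ is discarded from $\xi$ at rate $\e\ell$, and each point of
$\omega\setminus\xi$ enters $\xi$ at rate $\delta_1$.

Apart from motion, a site enters $\xi$ at a rate between $\min\delta_i$ and $\max\delta_i$, and leaves it
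at a rate between $\e\ell$ and $C\ell$. We may therefore couple $\xi^-_t\subset\xi_t\subset\xi_t^+$, where
$\xi^\pm$ start from $\xi_0$, use the same clocks, and have these extreme constant rates. Since $\cL_0$
leaves every Bernoulli law invariant, $\xi_t^\pm$ are Bernoulli sets. Their densities $q^\pm$ satisfy
\begin{equation}\label{sandwich}
\frac{a_0}\ell\leq q^-(t)\leq q^+(t)\leq\frac A\ell,\qquad A=\frac C\e,
\end{equation}
with $a_0>0$ independent of $\e$. Let $L_e^\xi\geq L_e$ be the distance to the next point of $\xi$,
defined like $L_e$. The first bound in \eqref{est1} follows for $L^\xi_e$, uniformly in $\e$, and hence
for $L_e$.

\medskip
\noindent\emph{Second step. Entropy of a sample.}
Let $\theta\in(0,1]$. Each cell, initial or newborn, is independently \emph{marked} with probability
$\theta$ and keeps its mark. Marks do not affect the dynamics, so given $\eta_t$ they are still
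independent with probability $\theta$. Let $\zeta_t$ be obtained from $\eta_t$ by replacing the types of
the unmarked cells by a symbol $*$. The process $\zeta_t$ need not be Markov, but pushes act on it.

Let $\mu_t$ be the law of $\zeta_t$. Let $\nu$ be the product probability measure whose one-site weights
are proportional to $1/\ell$ for $0$, to $1$ for $*$, and to $\theta$ for each of $1,\dots,K$. With
$f=\mu_t/\nu$, we set
\[
H(t)=\frac1{N^d}\sum_\zeta\mu_t\log f\geq0,\qquad
I(t)=\frac{2D}{N^d}\sum_{\zeta,x,e}\Big(\sqrt{\mu_t(\zeta^{x,e})}-\sqrt{\mu_t(\zeta)}\Big)^2,
\]
where the last sum runs over all possible pushes. Since $\mu_0\leq1$,
\begin{equation}\label{H0}
H(0)\leq N^{-d}\,\E|\omega_0|\log\ell+\theta|\log\theta|+K\theta+1/\ell .
\end{equation}
For $t>0$ we have $H'=N^{-d}\,\E[\cL\log f]$. Pushes preserve $\nu$, and
$(s-s')(\log s-\log s')\geq4(\sqrt s-\sqrt{s'})^2$. By symmetry, $\cL_0$ thus contributes at most $-I$, and
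\begin{equation}\label{entropy}
H(T)+\int_0^TI\,dt\leq H(0)+T\,\bE\cP,\qquad \cP=\delta\log\Lambda+b\log\Gamma .
\end{equation}
In this formula the direction $e$ is also uniformly distributed, $L=L_e(x)$, $\delta=\delta_{\eta(x)}$ and
$b=b_{\eta(x)}(L/\ell)$, with $\delta=b=0$ at a vacancy. The quantities $\Lambda$ and $\Gamma$ are the
factors by which $f$ is multiplied when the cell at $x$ dies, or divides in the direction $e$. The type
and the mark of the daughter are drawn according to the dynamics. Let $L'$ be the value of $L_e(x)$ after
the division. We put $\Lambda=0$ if $\delta=0$, and $\Gamma=0$, $L'=L$ if $b=0$, with $0\log0=0$.

We claim that, whatever the initial law,
\begin{equation}\label{three}
\bE\Big[\Lambda\frac L\ell\Big]\leq K+1,\qquad \bE\Big[\Gamma\frac\ell{L'}\Big]\leq1,\qquad
\bE\sqrt{\frac{L'}L}\leq4 .
\end{equation}
For a transition $\zeta\to\zeta'$ we have $\mu(\zeta)f(\zeta')/f(\zeta)=\mu(\zeta')\nu(\zeta)/\nu(\zeta')$.
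For a death at $x$, the sum of $\nu(\zeta)/\nu(\zeta')$ over the preimages of $\zeta'$ is
$\ell(1+K\theta)$. The first bound follows, because $\sum_{x\in\omega}L_e(x)\leq N^d$. For a division,
$\nu(\zeta)/\nu(\zeta')$ times the probability of the state of the daughter is at most $1/\ell$. A preimage
of $\zeta'$ is determined by the value of $L<L'$, which gives the second bound. For the third one,
consider two consecutive gaps of lengths $m$ and $m'$ between vacancies on a row. The cells of the first
gap contribute at most $\sum_{j<m}\sqrt{(j+m')/j}\leq2m+m'$, and we sum over the gaps. Every other site
contributes $1$.

We now write
\[
\cP=\delta\log\Big(\Lambda\frac L\ell\Big)+b\log\Big(\Gamma\frac\ell{L'}\Big)+b\log\frac{L'}L+(b-\delta)\log\frac L\ell .
\]
By \eqref{as1}, for a cell we have $b-\delta\geq c$ when $L/\ell$ is small, and $b-\delta<0$ when $L/\ell$
is large. Together with \eqref{three}, this gives
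\begin{equation}\label{Pbound}
\cP\leq\cP'-c\,\ind{x\notin\omega}\log_+\frac\ell L,\qquad \cP'\geq0,\qquad\bE[\cP'^2]\leq C .
\end{equation}
Insert this in \eqref{entropy}, which is also valid at all times before $T$. We obtain
\begin{equation}\label{Hbound}
\sup_{t\leq T}H(t)+\int_0^TI\,dt+\bE\Big[\ind{x\notin\omega}\log_+\frac\ell L\Big]\leq C\big(1+H(0)\big).
\end{equation}
The mean of $\ell^{|\omega|}$ under $\nu$ is at most $2^{N^d}$, so the entropy inequality gives
$\E|\omega_t|\log\ell\leq N^d(H(t)+\log2)$. This completes the proof of \eqref{est1}, and \eqref{est2}
follows from \eqref{Hbound} by Markov's inequality.

The same computation applies to the law of $\xi_t$, seen as a configuration with states $0$ and $*$ only.
Here we simply use $\log s\leq s$. The creations of points contribute at most $C\ell\,\E|\xi_t|$ to
$\E[\cL\log f]$, and the removals at most $C\ell\cdot N^d/\ell$. The corresponding dissipation $I^\xi$ thus
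satisfies
\begin{equation}\label{Ixi}
\int_0^TI^\xi\,dt\leq C_\e .
\end{equation}

\medskip
\noindent\emph{Third step. Two uses of the dissipation.}
For a function $\Psi(\zeta)$, write $\Psi'$ and $\mu'$ for the values after a push. By symmetry,
$\E\cL_0\Psi=\frac D2\sum(\mu-\mu')(\Psi'-\Psi)$. We factor
$\mu-\mu'=(\sqrt\mu-\sqrt{\mu'})(\sqrt\mu+\sqrt{\mu'})$ and use the symmetry again. Young's inequality
then gives
\begin{equation}\label{flux}
\frac1{N^d}\,\E\cL_0\Psi\leq\frac I2+\frac D{4N^d}\,\E\sum_{x,e}\big(\Psi(\zeta^{x,e})-\Psi(\zeta)\big)^2 .
\end{equation}

To prove \eqref{est3}, let $\theta=1$, $\|\phi\|_{C^1}=1$ and $X=\int n_i^N\phi$. Split $[-1,1]$ into $N$
equal intervals with centers $X_k$, and condition on the interval which contains $X(t')$. On average over
$k$, this increases $H(t')$ by at most $N^{-d}\log N$. Since \eqref{Hbound} holds for any initial law, the
dissipation of the conditioned processes on $[t',T]$ is bounded on average. A push changes $N^dX$ by at
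most $CL/N$, and a death or a division changes it by at most $C$. Apply \eqref{flux} to each conditioned
process with $\Psi=\lambda N^d|X-X_k|$, average over $k$, and use \eqref{est1}. This gives
\[
\E|X(t)-X(t')|\leq \frac CN+\frac C\lambda+C(1+\lambda)(t-t'),
\]
and we choose $\lambda=(t-t')^{-1/2}$. Theorem \ref{th:estimates} is proved. \qed

\medskip

The second use will be needed later. Let $e\perp e'$, let $z$ be vacant, and let $y=z+je+j'e'$ with
$0<|j|,|j'|<r$. If the broken line from $z$ to $z+je$ and then to $y$ contains no other vacancy, two
pushes bring the vacancy from $z$ to $y$. We call the result $\zeta^{z\to y}$. A given push occurs as the
first step for at most $2r$ triples $(\zeta,z,y)$, and likewise as the second step. Therefore
\begin{equation}\label{pair}
\frac1{N^d}\sum_{\zeta,z,y}\Big(\sqrt{\mu(\zeta^{z\to y})}-\sqrt{\mu(\zeta)}\Big)^2\leq\frac{4r}D\,I .
\end{equation}

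\section{Proof of Theorem \ref{th:pressure}}\label{sec:pressure}

The estimates above do not exclude that most vacancies gather in a few clusters. For this reason we first
study $\xi$, which cannot concentrate, and then compare it with $\omega$. In the first two steps $\e$ is
fixed.

A sequence of uniformly bounded functions $\chi(t,x,\eta)$ is called \emph{stable} if one push changes
$\chi$ by $o(1)$, uniformly. For functions of $\xi$ we ask the same when one point is added or removed. If
$F$ is a bounded function of $\eta(x)$, $L_e(x)$ and $L_{-e}(x)$, then $\av F$ is stable, because a push
changes $F$ on at most three rows and $d\geq2$. The same holds for $\xi$. Since
$\bE\av F^2=\bE[F\,\av{\av F}]$, we have for bounded $F$
\begin{equation}\label{lln}
\av F\ \text{stable and}\ \ \bE[\chi F]\to0\ \text{for all stable }\chi\quad\Longrightarrow\quad\bE\av F^2\to0 .
\end{equation}
All statements below hold for arbitrary sequences of functions. They are therefore uniform with respect
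to parameters such as a translation.

\medskip
\noindent\emph{First step. The density of $\xi$ varies slowly.}
Let $\ell\ll J\leq N/2$, let $h$ be uniform in $\{1,\dots,J\}$ and $y=x+he$. Let $\xi^{xy}$ be obtained by
exchanging the states of $x$ and $y$. For uniformly bounded $F=F(t,x,h,\xi)$, we claim that
\begin{equation}\label{swap}
\begin{aligned}
&\Big|\bE\big[\ell\ind{x\in\xi}F(\xi^{xy})-\ell\ind{y\in\xi}F(\xi)\big]\Big|\\
&\qquad\qquad\leq C_\e\frac JN\Big(\bE\big[\ell\ind{x\in\xi}F(\xi^{xy})^2+\ell\ind{y\in\xi}F(\xi)^2\big]\Big)^{1/2}+o(1).
\end{aligned}
\end{equation}
Indeed, let $\mu$ be here the law of $\xi_t$. The expectation on the left is the time average of
\[
\frac\ell{JN^d}\sum_{x,h}\ \sum_{\xi:\,x\in\xi,\ y\notin\xi}\big(\mu(\xi)-\mu(\xi^{xy})\big)F(\xi^{xy}).
\]
By \eqref{sandwich}, the terms with at least $k_0=\lceil2AJ/\ell\rceil$ points of $\xi$ between $x$ and $y$
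contribute $o(1)$. For the others, let $x=z_0,z_1,\dots,z_k=y$ be the consecutive points of
$S=\xi\cup\{y\}$ on the segment, so that $k\leq k_0$. The sets
$S\setminus\{z_k\},\dots,S\setminus\{z_0\}$ lead from $\xi$ to $\xi^{xy}$ by $k$ pushes. One of these
pushes, its rank and the number $k$ together determine $(\xi,x,h)$. Hence, summing over these terms,
\[
\frac\ell{JN^d}\sum\Big(\sqrt{\mu(\xi)}-\sqrt{\mu(\xi^{xy})}\Big)^2\leq\frac\ell J\,k_0^3\,\frac{I^\xi}{2D}
\leq C_\e\frac{J^2}{N^2}I^\xi .
\]
Now \eqref{swap} follows from \eqref{Ixi} and the Cauchy--Schwarz inequality.

For a set $Q$ with $|Q|\gg\ell$, let $u_Q(x)=\ell\,|\xi\cap(x+Q)|/|Q|$ and $v(x)=u_Q(x)-u_Q(x+he)$. We apply
\eqref{swap} to the stable function $F=|Q|^{-1}\sum_{q\in Q}\tanh v(x-q)$, with
$J=\lfloor\alpha N\rfloor$ and $\alpha$ small. This gives $\bE[v\tanh v]\leq C_\e\alpha+o(1)$, and thus
$\bE|v|\leq C_\e\sqrt\alpha+o(1)$. Using the $d$ directions in turn, $u_Q$ is within
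$C_\e\sqrt\alpha+o(1)$, in $L^1(\bP)$, of its average over $x+\{1,\dots,J\}^d$. If $Q$ lies within distance
$o(N)$ of the origin, this average does not depend on $Q$, up to $o(1)$. We set
\[
u=\min\big(A,\max(a_0,\ell\av{\mathbf 1_\xi})\big).
\]
This function is stable, and the truncation is negligible by \eqref{sandwich}. Letting $\alpha\to0$, we
find
\begin{equation}\label{twoblock}
\bE|u_Q-u|\to0\qquad\text{if }|Q|\gg\ell\text{ and }Q\text{ lies within distance }o(N)\text{ of }0 .
\end{equation}
In particular, translations of size $o(N)$ change $u$ by $o(1)$ in $L^1(\bP)$.

Next, let $F$ be uniformly bounded. Suppose that, for some constant $R$ and direction $e$, it changes by
$o(1)$ when a point of the line $x+\Z e$ at distance more than $R\ell$ from $x$ is added to $\xi$. Apply
\eqref{swap} to $F(\xi\setminus\{x\})$ with $\ell\ll J\ll N$, and then \eqref{twoblock} with
$Q=\{e,2e,\dots,Je\}$. We obtain
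\begin{equation}\label{mecke}
\bE\big[(\ell\ind{x\in\xi}-u)\,F(\xi\setminus\{x\})\big]\to0 .
\end{equation}
Finally, we take $F=u(x)-u(y)$ and $J=\lfloor\alpha N\rfloor$ in \eqref{swap}, and evaluate both sides with
\eqref{mecke} at $x$ and at $y$. The result is
\begin{equation}\label{H1}
\limsup_{N\to\infty}\bE\,|u(x+he)-u(x)|^2\leq C_\e\alpha^2 .
\end{equation}

\medskip
\noindent\emph{Second step. The set $\xi$ is locally Poisson.}
Fix $s,s'\geq0$ and a stable $\chi$. For $0\leq j\leq s\ell$, let
\[
S_j=\bE\big[Y\,e^{uj/\ell}\,\ind{L^\xi_e>j}\big],\qquad Y=\chi\,\ind{L^\xi_{-e}>s'\ell}.
\]
Then
\[
\ell(S_j-S_{j-1})=\bE\big[Ye^{uj/\ell}\ind{L_e^\xi\geq j}\big(u-\ell\ind{x+je\in\xi}\big)\big]+O(1/\ell).
\]
This tends to zero uniformly in $j$. Indeed, we may replace $u(x)$ by $u(x+je)$ in the last factor, and
apply \eqref{mecke} at the site $x+je$ with a line orthogonal to $e$. We sum over $j$, replace $\chi$ by
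$\chi e^{-us}$, and repeat the argument in the direction $-e$. This gives
\begin{equation}\label{poissonxi}
\bE\Big[\chi\Big(\ind{L_e^\xi>s\ell,\ L^\xi_{-e}>s'\ell}-e^{-u(s+s')}\Big)\Big]\to0 .
\end{equation}
We now use \eqref{lln}, approximate $g$ by step functions, and control large values by the exponential
tails of $L^\xi_e/\ell$. For every admissible $g$, we find
\begin{equation}\label{llnxi}
\bE\big|\av{g(L^\xi_e/\ell,L^\xi_{-e}/\ell)}-\bar g(u)\big|\to0 .
\end{equation}

\medskip
\noindent\emph{Third step. Comparison of $\xi$ and $\omega$.}
We write $o_\e$ for a quantity whose upper limit as $N\to\infty$ tends to zero with $\e$. Since
$L_e\leq L_e^\xi$, \eqref{est2} and \eqref{poissonxi} give
\begin{equation}\label{tight}
\limsup_{N\to\infty}\bP(u>R)\leq C/\log R\qquad(R>1),
\end{equation}
with $C$ independent of $\e$. As $u\leq C/\e$, the choice $R=\e^{-1/2}$ shows that $\e\,\bE u=o_\e$.

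The number $|\omega\setminus\xi|$ increases only when a point is discarded. It decreases at each division
for which $L_e\neq L_e^\xi$. Consequently,
\[
\bE\big[b\,\ind{L_e\neq L_e^\xi}\big]\leq CN^{-d}\,\E|\omega_0|+C\e\,\bE[\ell\ind{x\in\xi}]=o_\e .
\]
A point of $\omega\setminus\xi$ preceded by $m$ consecutive cells contributes at least $c\min(m,\ell)$ to the
sum over $x$ on the left. For $R\geq1$, at most $R\min(m,\ell)$ of these cells have $L_e\leq R\ell$. With
\eqref{est1}, we deduce that
\begin{equation}\label{same}
\bP\big(x\in\omega,\ \text{or }L_e(x)\neq L_e^\xi(x)\text{ for some }e\big)=o_\e .
\end{equation}
Let $W=\ell/\av{L_{e_1}}$, which depends on $\eta$ only. A push changes $1/W$ by at most
$2N/(\ell h_N)=o(1)$, so $\min(W,R)$ and $e^{-sW}$ are stable. By \eqref{llnxi}, \eqref{tight} and
\eqref{same},
\begin{equation}\label{Wu}
\bP(|W-u|>\kappa)=o_\e\qquad\text{for all }\kappa>0 .
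\end{equation}
In particular, translations of size $o(N)$ change $W$ by $o(1)$ in probability.

Let $r=\lfloor\rho\ell\rfloor$ with $\rho>0$ small. We call a site $z$ \emph{isolated} if $L_e(z)>r$ for all
$e$. For $e\perp e'$, let $Q=\{je+j'e':\ 1\leq j\leq r,\ 0\leq j'<r\}$, and let $k(x)$ be the number of
isolated vacancies in $x+Q$. Note that $k\leq r$. We claim that, for all $\kappa>0$,
\begin{equation}\label{isol}
\lim_{\rho\to0}\limsup_{N\to\infty}\Big[\bP(x\text{ is not an isolated cell})
+\bP\Big(\Big|\frac{\ell k}{r^2}-W\Big|>\kappa\Big)\Big]=0 .
\end{equation}
The first term is controlled by \eqref{est1} and \eqref{est2}. For the second, note that $r^2\gg\ell$. By
\eqref{twoblock} and \eqref{Wu}, it suffices to compare $\xi$ with the set of isolated vacancies. Their
symmetric difference consists of points of three kinds.

The first kind are the points of $\xi$ with $L_e^\xi\leq r$ for some $e$. Let $0\leq\beta\leq1$ be a
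Lipschitz function equal to $1$ on $[0,R]$ and to $0$ beyond $2R$. We apply \eqref{mecke} to
\[
F=\ind{\min_eL_e^\xi\leq r}\,|Q|^{-1}\sum_{q\in Q}\beta(u(x-q)).
\]
The number of such points in $x+Q$, multiplied by $\beta(u(x))\,\ell/r^2$, then has mean at most
$CR/|\log\rho|+o(1)$. This is enough in view of \eqref{tight}.

The second kind are the isolated vacancies outside $\xi$. The $r$ sites before such a vacancy have
$L_e\neq L^\xi_e$. The third kind are the points of $\xi$ with $L_e\leq r<L_e^\xi$ for some $e$. Such a point
bounds a gap of $\xi$ which has at least $r$ sites and contains a vacancy, and every site of this gap
satisfies the event in \eqref{same}. The points of these two kinds thus contribute at most $o_\e/\rho$ in
mean. We let $\e\to0$, then $\rho\to0$, then $R\to\infty$, and \eqref{isol} follows.

\medskip
\noindent\emph{Fourth step. All types see the same vacancies.}
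We prove that, for every stable $\chi(t,x,\eta)$,
\begin{equation}\label{poisson}
\bE\Big[\chi\,\ind{\eta(x)=i}\Big(\ind{L_e>s\ell,\ L_{-e}>s'\ell}-e^{-W(s+s')}\Big)\Big]\to0 .
\end{equation}
It suffices to show that the upper limit is nonpositive when $0\leq\chi\leq1$. Indeed, the sum of the $2K$
expressions obtained with $\chi$ and $1-\chi$ and all types tends to zero, by \eqref{poissonxi},
\eqref{same} and \eqref{Wu}.

Let $Y=\chi\ind{\eta(x)=i}\ind{L_{-e}>s'\ell}$, and let $q\geq0$ be an integer. Consider the triples
$(\eta,z,y)$ such that
\begin{itemize}
\item $L_e(x)>(q+1)r$;
\item $z$ is one of the $k=k(x+qre)$ isolated vacancies of $x+qre+Q$;
\item $y$ is one of the isolated cells $x+je$ with $qr<j\leq(q+1)r$, whose number we call $k'$.
\end{itemize}
The configuration $\eta'=\eta^{z\to y}$ is well defined, and on the line $x+\Z e$ it differs from $\eta$ only
at $y$. Thus $Y(\eta')=Y(\eta)+o(1)$, and $y$ is the first vacancy after $x$ in $\eta'$. In particular
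$(\eta',z)$ determines the triple, and $z$ takes at most $r^2$ values. If $\mu$ is the law of $\eta_t$, this
gives
\[
\E\big[Y\ind{qr<L_e\leq(q+1)r}\big]\geq\frac1{r^2}\sum_{\eta,z,y}\mu(\eta')\,Y(\eta').
\]
The sums $r^{-2}\sum\mu(\eta')$ and $r^{-2}\sum\mu(\eta)$ are at most $1$, and a pair $(z,y)$ occurs for at
most $r$ sites $x$. By \eqref{pair} and \eqref{Hbound} with $\theta=1$, replacing $\mu(\eta')$ by $\mu(\eta)$
costs $O(D^{-1/2})$ after averaging in $t$ and $x$. Hence
\[
\bE\big[Y\ind{qr<L_e\leq(q+1)r}\big]\geq\bE\Big[Y\ind{L_e>(q+1)r}\,\frac{kk'}{r^2}\Big]-o(1).
\]
Let $W_R=\min(W,R)$. By \eqref{isol} we have $\limsup_N\bE(\rho W_R-kk'/r^2)_+\leq\rho\,\sigma(\rho)$, where
$\sigma(\rho)\to0$ as $\rho\to0$ and $\sigma$ does not depend on $q$. We arrive at
\[
\bE\big[Y(1+\rho W_R)\ind{L_e>(q+1)r}\big]\leq\bE\big[Y\ind{L_e>qr}\big]+\rho\,\sigma(\rho)+o(1).
\]
Let $q_0=\lfloor s/\rho\rfloor$. We use this inequality with $\chi(1+\rho W_R)^{q-q_0}$ in place of $\chi$,
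and sum over $q<q_0$. Letting $N\to\infty$, $\rho\to0$ and $R\to\infty$, we find
\[
\limsup_{N\to\infty}\bE\big[Y\big(\ind{L_e>s\ell}-e^{-sW}\big)\big]\leq0 .
\]
The same bound in the direction $-e$, with $\chi e^{-sW}$ in place of $\chi$, completes the proof of
\eqref{poisson}.

As in the second step, it follows that for admissible $g$ and stable $\chi$,
\begin{equation}\label{replace}
\bE[\chi F]\to0\quad\text{and}\quad\bE|\av F|\to0,\qquad
F=\ind{\eta=i}\big[g(L_e/\ell,L_{-e}/\ell)-\bar g(W)\big].
\end{equation}
Here we use that all moments of $1/W$ are bounded, by \eqref{est1}.

\medskip
\noindent\emph{Fifth step. Identification of the pressure.}
The vacancies evolve on the time scale $1/\ell$, and we have to exclude oscillations on that scale. Let
$U=\ell\mathbf 1_\xi$. For $\phi\in C^3(\T^d)$, we claim that
\begin{equation}\label{fast}
\Big|\frac1\ell\,\cL\!\int U\phi+\int u^{-2}\Delta\phi+\sum_i\int n_i^NG_i(u^{-2})\,\phi\Big|
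\leq Z_1\|\phi\|_{C^3}+Z_2\|\phi\|_\infty,
\end{equation}
where $Z_1$, $Z_2$ do not depend on $\phi$, $\bE Z_1\to0$ and $\bE Z_2=o_\e$.

By \eqref{gradient} and \eqref{as2}, motion contributes
$-\sum_k\int\ell^{-2}L^\xi_{e_k}L^\xi_{-e_k}\p_k^2\phi$ to the first term, up to an error of type $Z_1$. We
take block averages and use \eqref{llnxi} with $g=ss'$, for which $\bar g(u)=u^{-2}$. Creation of points
contributes $\sum\delta_i\int n_i^N\phi$, up to an error of the same type. A division removes the point
$x+L_ee$ from $\xi$ when $L_e=L_e^\xi$. By \eqref{same}, \eqref{replace} and \eqref{Wu}, divisions therefore
contribute $-\sum\int n_i^N\,\overline{b_i}(u)\phi$, up to errors of both types, and
$\overline{b_i}(u)-\delta_i=G_i(u^{-2})$. Discarded points contribute $-\e\int U\phi$, which is of type
$Z_2$. This proves \eqref{fast}.

Let $\vartheta$ be a smooth even mollifier. Let $S$ be a smooth function with bounded first and second
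derivatives, independent of $\e$, such that $S'(v)=v^{-2}$ for $v\geq a_0$. Fix a partition $(t_k)$ of
$[0,T]$, and for $t_k\leq t<t_{k+1}$ set
\[
V(t)=\int\big[p^N(t_k)\,\vartheta*U-S(\vartheta*U)\big],\qquad
\phi=\vartheta*\big[p^N(t_k)-S'(\vartheta*U)\big].
\]
Thus $\phi$ is the derivative of $V$ with respect to $U$. We apply Dynkin's formula to $V/\ell$ on each
interval. The boundary terms are $O(1/\ell)$. A motion changes $\vartheta*U$ by $O(\ell L_e^\xi N^{-d-1})$,
and any other transition changes it by $O(\ell N^{-d})$. The second order terms are therefore
$O(\ell N^{-d})$. From \eqref{fast} we obtain
\[
\Big|\bE\Big[\int u^{-2}\Delta\phi+\sum_i\int n_i^NG_i(u^{-2})\,\phi\Big]\Big|\leq o_\e .
\]
The upper limit in $N$ is bounded independently of $\vartheta$ and of the partition, because
$\|\phi\|_\infty\leq C$.

By \eqref{H1}, the laws of $(u(t),n^N(t))$ under $\bP$ are tight in $L^2(\T^d)\times\cK$. Any limit $(u,m)$
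satisfies $a_0\leq u\leq A$ and $\E\|\nabla u\|_2^2\leq C_\e$. By \eqref{est3} and the continuity of
$p[\cdot]$, we may replace $p^N(t_k)$ by $p^N(t)$ as the partition is refined. We pass to the limit and then
remove the mollifier, which is possible because $u\in H^1\cap L^\infty$. The test function converges in $H^1$
to $\phi=p[m]-u^{-2}$. Subtracting the equation \eqref{eqp} for $p[m]$, we find that
\[
\E\int\Big[|\nabla(p[m]-u^{-2})|^2+\sum_im_i\big(G_i(u^{-2})-G_i(p[m])\big)\big(p[m]-u^{-2}\big)\Big]
\]
is bounded by a quantity which tends to zero with $\e$. The $G_i$ are strictly decreasing, and $p[m]$ takes
its values in a fixed compact subset of $(0,\infty)$. Hence $\bP(|u-w^N|>\kappa)=o_\e$ for all $\kappa>0$.
By \eqref{Wu}, we conclude that $W-w^N\to0$ in $\bP$-probability.

We may therefore replace $W$ by $w^N$ in \eqref{isol} and \eqref{replace}, and we do so from now on. This
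proves \eqref{loceq}. The last assertion of the theorem is the case $g(s,s')=s$. \qed

\section{Proof of Theorem \ref{th:limit}}\label{sec:limit}

We fix a large constant $M$ and mark the cells with probability $\theta=M/\ell$. Then $H(0)\to0$ by
\eqref{H0} and \eqref{as3}.

\medskip
\noindent\emph{First step. The sharp bound on the dissipation.}
We prove that
\begin{equation}\label{sharp}
\int_0^TI\,dt\leq\E\int_0^T\!\!\int\frac{|\nabla p^N|^2}{2p^N}\,dx\,dt+o(1).
\end{equation}
Write $w=w^N(t,x)$. This function is stable and bounded away from zero. By \eqref{replace} and \eqref{eqp},
\[
\bE[(\delta-b)\log w]=\frac12\,\bE\int\sum_in_i^NG_i(p^N)\log p^N+o(1)=\bE\int\frac{|\nabla p^N|^2}{2p^N}+o(1).
\]
In view of \eqref{entropy}, we have to show that $\bE\cP\leq\bE[(\delta-b)\log w]+o(1)$.

On the event where $\Lambda/w\leq R$ and $w\Gamma\leq R$, the inequality $\log s\leq s-1$ gives
\[
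\cP\leq(\delta-b)\log w+\delta\big[\min(\Lambda/w,R)-1\big]+b\big[\min(w\Gamma,R)-1\big].
\]
Outside this event, the left side is at most $\cP'$ and the right side is at least $-C$. By \eqref{three},
\eqref{est1} and \eqref{est2}, the variables $\Lambda$ and $\Gamma$ are tight. By \eqref{Pbound}, the
complement of the event is therefore negligible as $R\to\infty$. It remains to prove, for fixed $R$, that
\begin{equation}\label{goal}
\bE[\delta\min(\Lambda/w,R)]\leq\bE\delta+o(1),\qquad\bE[b\min(w\Gamma,R)]\leq\bE b+o(1).
\end{equation}
The rates depend on types which $\zeta$ does not show. We will see that $\Lambda$ and $\Gamma$ are almost
constant on small squares, so that only averages of the rates matter. These averages can be read from the
marks.

Let $r=\lfloor\rho\ell\rfloor$, and write $o_\rho$ for a quantity whose upper limit as $N\to\infty$ tends to
zero with $\rho$. In this step we also require of an isolated site $z$ that no site $z+je$, with
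$1\leq j\leq r$ and $e$ arbitrary, holds a marked cell. Given $\eta$, this fails with probability at most
$2dM\rho$, so \eqref{isol} remains true. An isolated unmarked cell is called \emph{free}. We write $\zeta+x$
when the unmarked cell at $x$ is replaced by a vacancy, and $\zeta-z$ for the inverse operation.

Choose uniformly a translate $Q$ of an $r\times r$ square in the plane $(e_1,e_2)$. Choose $x$ and $x'$
independently and uniformly in $Q$. Choose $z$ uniformly among the $k$ isolated vacancies of $Q$, and omit
all terms involving $z$ if $k=0$. The site $x$ is still uniform in $\T_N$. Outside an event of probability
$o_\rho$, the following properties hold:
\begin{itemize}
\item the cells $x$ and $x'$ are free and lie in different rows and columns;
\item the daughter of $x$ is unmarked;
\item $\ell k/r^2$ is close to $w$, and in particular $k\geq cr^2/\ell$.
\end{itemize}
On this good event $\Omega$ we have $\Lambda=\Lambda_x$, and we use the notation
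\[
\Lambda_x=\ell\,\frac{\mu(\zeta+x)}{\mu(\zeta)},\qquad
\gamma_z=\frac1\ell\,\frac{\mu(\zeta-z)}{\mu(\zeta)},\qquad
\Gamma=\frac1\ell\,\frac{\mu(\zeta^{x,e}-x)}{\mu(\zeta)}\quad\text{if }b>0 .
\]

Pushes along segments of unmarked cells change nothing in $\zeta$ except the position of the vacancy. Thus
$\zeta+x'=(\zeta+x)^{x\to x'}$. A pair of sites lies in at most $r^2$ squares, so \eqref{pair} and
\eqref{Hbound} give
\begin{equation}\label{Lam}
\bE\big[\mathbf 1_\Omega(\sqrt{\Lambda_x}-\sqrt{\Lambda_{x'}})^2\big]
\leq\frac\ell{r^2}\cdot\frac{Cr}D\leq\frac C{\rho D}.
\end{equation}
Similarly, $z$ is not on the line $x+\Z e$, because $x$ is isolated. The push at $(x,e)$ therefore takes
$\zeta-z$ to $\zeta^{x,e}-z$. The move $x\to z$ then meets only unmarked cells and leads to
$\zeta^{x,e}-x$. In the expectation below, a quadruple $(\zeta,x,e,z)$ contributes the squared difference of
$\sqrt\mu$ between the two ends of this path. Its weight is at most
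\[
\frac1\ell\cdot\frac{r^2}{N^d}\cdot\frac1{r^2}\cdot\frac{C\ell}{r^2}=\frac C{N^dr^2}.
\]
The first push determines the quadruple up to $4r^2$ choices of $z$. The move $x\to z$ determines it up to
$C\ell$ choices of $(e,L)$, since $L\leq C\ell$ when $b>0$. Hence
\begin{equation}\label{Gam}
\bE\big[\mathbf 1_\Omega\ind{b>0}(\sqrt\Gamma-\sqrt{\gamma_z})^2\big]
\leq\frac C{r^2}\Big(\frac{r^2}D+\frac{\ell r}D\Big)\leq\frac C{\rho D}.
\end{equation}

Let $\hat\delta$ and $\hat b$ be the averages of $\delta$ and $b$ over the marked cells of $Q$ and over the
directions. They are set to zero if $Q$ has no mark. These are functions of $\zeta$. Since
$\theta r^2\to\infty$ and vacancies are rare, they differ by $o(1)$ in $L^1(\bP)$ from the averages over all
sites of $Q$.

By \eqref{Lam} and \eqref{isol}, we may replace $\Lambda/w$ by $r^2\Lambda_{x'}/(\ell(k+1))$ in the first
expression of \eqref{goal}. We then average over $x$, replace the average by $\hat\delta$, and drop the
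truncation. This gives
\[
\bE[\delta\min(\Lambda/w,R)]\leq
\bE\Big[\frac{\hat\delta}{k+1}\sum_{x'\in Q\text{ free}}\frac{\mu(\zeta+x')}{\mu(\zeta)}\Big]+o_\rho
\leq\bE\hat\delta+o_\rho .
\]
The last inequality is a change of variables. The configuration $\zeta+x'$ has the same value of
$\hat\delta$ as $\zeta$, and it has exactly $k+1$ isolated vacancies in $Q$, one of which is $x'$.

In the same way, \eqref{Gam} allows us to replace $w\Gamma$ by $\ell k\gamma_z/r^2$, and
\[
\bE[b\min(w\Gamma,R)]\leq\bE\Big[\frac{\hat b}{r^2}\sum_{z}\frac{\mu(\zeta-z)}{\mu(\zeta)}\Big]+o_\rho
\leq\bE\Big[\frac1{r^2}\sum_{z\in Q\text{ free}}\hat b(\zeta+z)\Big]+o_\rho ,
\]
where the first sum runs over the isolated vacancies of $Q$. A new vacancy $z\in Q$ changes the division rate
of a given cell of $Q$ for at most $2r$ values of $z$. The last expectation is thus at most
$\bE\hat b+C/r$. Letting $\rho\to0$, we obtain \eqref{goal}, and hence \eqref{sharp}.

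\medskip
\noindent\emph{Second step. Comparison with a solution.}
Let $n$ be any weak solution with $n(0)=n^0$, and let $p=p[n]$. One exists by the Appendix. Let $\Pi$ be the
projection on the Fourier modes in a ball, and let $\psi(t,x)$ be smooth. We consider the quadratic
functional
\[
\cG(t,m)=\frac12\|\Pi(m-n(t))\|_{-1}^2-\int\Big(\sum_im_i-1\Big)\psi(t).
\]
Its last term vanishes on $\cK$, but it contributes to the derivative in $m$. At $m=n^N$, this derivative is
\[
\phi_i=\chi_i-\psi,\qquad\chi_i=\Pi(1-\Delta)^{-1}(n_i^N-n_i).
\]
The functions $\phi_i$ and their gradients are stable.

We apply Dynkin's formula to $\cG(t,\tilde n^N)$, where $\tilde n_i^N=\theta^{-1}\ind{\zeta=i}$. We have
$\theta N^d\to\infty$, and vacancies are rare by \eqref{est1}. Hence the integral of $\tilde n^N-n^N$ against a
fixed smooth function tends to zero in every $L^q(\PP)$, $q<\infty$, uniformly in time. We may thus evaluate
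$\cG$ and its derivatives at $n^N$, up to $o(1)$.

The explicit dependence on time contributes, by \eqref{eq1},
\begin{equation}\label{T1}
\sum_i\int n_i\nabla p\cdot\nabla\chi_i-\sum_{i,j}\int n_iG_{ij}(p)\chi_j .
\end{equation}
For deaths and divisions, the displacement of the pushed cells contributes $O(\ell/N)$, and the second order
terms are $O(1/(\theta N^d))$. By \eqref{replace} and \eqref{eqp}, what remains is, in mean and up to $o(1)$,
\begin{equation}\label{T2}
\sum_{i,j}\int n_i^NG_{ij}(p^N)\phi_j=\sum_{i,j}\int n_i^NG_{ij}(p^N)\chi_j-\int\nabla p^N\cdot\nabla\psi .
\end{equation}

For motion we use \eqref{flux} with $\Psi=N^d\cG(t,\tilde n^N)$, which is a function of $\zeta$. By
\eqref{est1}, the number of marks on a pushed row has bounded moments. Therefore, up to an error which tends to
zero in $L^2$,
\[
\sqrt D\,\big(\Psi(\zeta^{x,e})-\Psi(\zeta)\big)=\frac1{\theta\ell}\sum_{y\text{ pushed and marked}}a_y,
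\qquad a_y=\p_e\phi_{\eta(y)}(y/N).
\]
Given $\eta$, the mean square of the right side is at most
\[
\frac1{\ell^2}\Big[\Big(\sum_{y\text{ pushed}}a_y\Big)^2+\frac1\theta\sum_{y\text{ pushed}}a_y^2\Big]
\leq\frac{L_e(x)+\ell/M}{\ell^2}\sum_{y\text{ pushed}}a_y^2 .
\]
The cell $y$ is pushed from the sites $x=y-je$ with $0\leq j<L_{-e}(y)$, and then $L_e(x)=j+L_e(y)$. After
summation in $x$, the coefficient of $a_y^2$ is at most $g(L_e(y)/\ell,L_{-e}(y)/\ell)$, where
\[
g(s,s')=\frac{s'^2}2+ss'+\frac{s'}M,\qquad\bar g(w^N)=2p^N+\frac{\sqrt{p^N}}M .
\]
By \eqref{flux}, \eqref{replace} and \eqref{sharp}, the contribution of motion is at most, in mean and up to
$o(1)$,
\begin{equation}\label{T3}
\int\frac{|\nabla p^N|^2}{4p^N}+\sum_i\int\Big(p^N+\frac CM\Big)n_i^N\,|\nabla\chi_i-\nabla\psi|^2 .
\end{equation}

We add \eqref{T1}, \eqref{T2} and \eqref{T3}. Since $\sum n_i^N=1$, the terms without $\chi$ and $M$ form a
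perfect square,
\[
\int\Big[\frac{|\nabla p^N|^2}{4p^N}-\nabla p^N\cdot\nabla\psi+p^N|\nabla\psi|^2\Big]
=\int p^N\Big|\nabla\psi-\frac12\nabla\log p^N\Big|^2 .
\]
This is where the exact constant in \eqref{sharp} is needed. After $N\to\infty$, we let $M\to\infty$, we let
$\Pi$ tend to the identity, and we let $\psi\to\frac12\log p$ in $L^2(0,T;H^1)$. These three limits are uniform
with respect to $n^N\in\cK$. We obtain
\begin{equation}\label{final}
\frac12\limsup_{N\to\infty}\E\|n^N(T)-n(T)\|_{-1}^2\leq
\limsup_{N\to\infty}\int_0^T\E\,\mathcal R(n^N(t),n(t))\,dt .
\end{equation}
Here, for $m,n\in\cK$, with $P=p[m]$, $p=p[n]$ and $\chi=(1-\Delta)^{-1}(m-n)$,
\begin{equation}\label{defR}
\begin{aligned}
\mathcal R(m,n)={}&\int\frac P4\Big|\nabla\log\frac Pp\Big|^2+\sum_i\int Pm_i|\nabla\chi_i|^2
+\sum_i\int\Big(n_i-\frac Pp\,m_i\Big)\nabla p\cdot\nabla\chi_i\\
&+\sum_{i,j}\int\big(m_iG_{ij}(P)-n_iG_{ij}(p)\big)\chi_j .
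\end{aligned}
\end{equation}
We show in the Appendix that
\begin{equation}\label{yud}
\mathcal R(m,n)\leq C\varpi\big(\|m-n\|_{-1}^2\big),\qquad\varpi(y)=y\log(20/y).
\end{equation}
The function $\varpi$ is concave and increasing on $[0,2]$, and $\|m-n\|^2_{-1}\leq2$. Let
$y(t)=\limsup_N\E\|n^N(t)-n(t)\|_{-1}^2$. By Jensen's inequality and Fatou's lemma, \eqref{final} gives
\[
y(T)\leq C\int_0^T\varpi(y(t))\,dt\qquad\text{for every }T>0 .
\]
Osgood's lemma yields $y\equiv0$. The convergence of $p^N$ follows from the continuity of $p[\cdot]$. Since $n$
was an arbitrary weak solution with initial value $n^0$, it is unique. \qed

\section{Conclusion and perspectives}

We have derived the incompressible multi-species model of tissue growth from volume exclusion and pushing
alone. The pressure, Darcy's law, the homeostatic pressures and the absence of self-diffusion all appear in the
limit. Formula \eqref{defG} expresses the growth laws through rates that are defined for a single cell.

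The main restriction is that the tissue is confluent. We have not treated growth into empty space, for which
one expects the free boundary problem of \cite{PQV,BPPS}. The dissipation $\int|\nabla p|^2/p$ diverges
logarithmically at a moving boundary where $p$ vanishes. The bound \eqref{sharp} would therefore have to be
localized.

We do not expect that either divergence in \eqref{as2} can be dropped, although we do not prove this. If
$\ell$ stays bounded, the vacancies keep a positive density, and self-diffusion should survive as in
\cite{Quastel}. If $D$ stays bounded, the pushed rows have macroscopic length, and the limit should be
nonlocal. It also remains open to obtain a rate of convergence, and to find models with contact interactions
for the compressible system of \cite{GPS} and for populations with different mobilities.

\appendix
\section{The limit system}

\noindent\emph{The pressure.}
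We have $G_i(p)+\delta_i=\int_0^\infty(1-e^{-s/\sqrt p})\,(-db_i(s))$. Thus $G_i$ is smooth with $G_i'<0$ on
$(0,\infty)$, and it decreases from $b_i(0^+)-\delta_i>0$ to $-\delta_i$. The $G_{ij}$ are smooth for the same
reason. The constants $\min P_i$ and $\max P_i$ are a subsolution and a supersolution of \eqref{eqp}. There is
therefore a solution between them, and it is unique by monotonicity. Its Laplacian is bounded, so the
Calder\'on--Zygmund estimate gives
\[
\|D^2p[m]\|_q\leq Cq\quad(2\leq q<\infty),\qquad\|p[m]\|_{C^{1,1/2}}\leq C .
\]
With the notation of \eqref{defR}, we test the difference of the two equations with $P-p$ and find
\[
\int|\nabla(P-p)|^2+c\int(P-p)^2\leq\sum_i\int(m_i-n_i)\,G_i(p)(P-p)\leq C\|m-n\|_{-1}\|P-p\|_{H^1}.
\]
Hence $\|P-p\|_{H^1}\leq C\|m-n\|_{-1}$. By interpolation, $p[\cdot]$ is uniformly continuous from $\cK$ to
$C^1$.

\medskip
\noindent\emph{Proof of \eqref{yud}.}
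Let $y=\|m-n\|_{-1}^2=\|\chi\|_{H^1}^2$. The first two terms of \eqref{defR} are at most $Cy$. Replacing $P$ by
$p$ in the other two costs at most $Cy$. The last term is then at most $Cy$, because multiplication by
$G_{ij}(p)$ is bounded on $H^1$. Since $m_i-n_i=\chi_i-\Delta\chi_i$, the remaining term is a sum of
\[
\int(\Delta\chi_i-\chi_i)\,\nabla p\cdot\nabla\chi_i
=\int\Big[\frac12\Delta p\,\big(\chi_i^2+|\nabla\chi_i|^2\big)-D^2p(\nabla\chi_i,\nabla\chi_i)\Big].
\]
We have $\|\nabla\chi\|_\infty\leq C$, because $m-n$ is bounded. H\"older's inequality then bounds this integral
by $Cy+Cq\,y^{1-1/q}$, and we choose $q=\log(20/y)$.

\medskip
\noindent\emph{Existence.}
Let $\kappa,\tau>0$. On each interval $[k\tau,(k+1)\tau]$, we freeze $p=p[n(k\tau)]$ and solve
\[
\p_tn_j=\kappa\Delta n_j+\nabla p\cdot\nabla n_j+\sum_in_iG_{ij}(p)-n_j\sum_in_iG_i(p).
\]
Since $G_{ij}\geq0$ for $i\neq j$, the maximum principle preserves $n_j\geq0$. Summing the equations shows that
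$\sum n_j=1$ is preserved. For fixed $\kappa$, the solutions are bounded in
$L^2(0,T;H^1)\cap H^1(0,T;H^{-1})$. The Aubin--Lions lemma allows us to let $\tau\to0$. In the limit
$p=p[n]$, and by \eqref{eqp} the equation is \eqref{eq1} with the additional term $\kappa\Delta n_j$.

Now $\p_tn$ is bounded in $L^\infty(0,T;H^{-2})$, uniformly in $\kappa\leq1$. A subsequence therefore converges
in $C([0,T];\cK)$ for every $T$ as $\kappa\to0$. The pressures converge in $C([0,T];C^1)$, so the limit is a
weak solution of \eqref{eq1}.

\begin{thebibliography}{99}

\bibitem{AD} D.~Aldous and P.~Diaconis. Hammersley's interacting particle process and longest increasing
subsequences. {\em Probab. Theory Related Fields}, 103:199--213, 1995.

\bibitem{Basan} M.~Basan, T.~Risler, J.-F. Joanny, X.~Sastre-Garau, and J.~Prost. Homeostatic competition
drives tumor growth and metastasis nucleation. {\em HFSP J.}, 3:265--272, 2009.

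\bibitem{BPPS} F.~Bubba, B.~Perthame, C.~Pouchol, and M.~Schmidtchen. Hele-Shaw limit for a system of two
reaction-(cross-)diffusion equations for living tissues. {\em Arch. Ration. Mech. Anal.}, 236:735--766, 2020.

\bibitem{ByDr} H.~Byrne and D.~Drasdo. Individual-based and continuum models of growing cell populations: a
comparison. {\em J. Math. Biol.}, 58:657--687, 2009.

\bibitem{CLM} M.~A.~J. Chaplain, T.~Lorenzi, and F.~R. Macfarlane. Bridging the gap between individual-based
and continuum models of growing cell populations. arXiv:1812.05872.

\bibitem{CDJ} L.~Chen, E.~S. Daus, and A.~J\"ungel. Rigorous mean-field limit and cross-diffusion.
{\em Z. Angew. Math. Phys.}, 70:122, 2019.

\bibitem{Chen} L.~H.~Y. Chen. Poisson approximation for dependent trials. {\em Ann. Probab.}, 3:534--545, 1975.

\bibitem{David} N.~David. Phenotypic heterogeneity in a model of tumour growth: existence of solutions and
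incompressible limit. {\em Comm. Partial Differential Equations}, 48:678--710, 2023.

\bibitem{DHHP} M.~Doumic, S.~Hecht, M.~Hoffmann, and D.~Peurichard. Scaling limits for a population model with
growth, division and cross-diffusion. arXiv:2410.13329.

\bibitem{Drasdo} D.~Drasdo. Coarse graining in simulated cell populations. {\em Adv. Complex Syst.},
8:319--363, 2005.

\bibitem{Elbar} C.~Elbar. Global existence for a system without self-diffusion and different mobilities.
arXiv:2604.14775.

\bibitem{FS} M.~Fathi and M.~Simon. The gradient flow approach to hydrodynamic limits for the simple exclusion
process. In {\em From Particle Systems to Partial Differential Equations III}. Springer, 2016.

\bibitem{FIS} S.~Feng, I.~Iscoe, and T.~Sepp\"al\"ainen. A microscopic mechanism for the porous medium
equation. {\em Stochastic Process. Appl.}, 66:147--182, 1997.

\bibitem{GQ} J.~Gravner and J.~Quastel. Internal DLA and the Stefan problem. {\em Ann. Probab.},
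28:1528--1562, 2000.

\bibitem{GPV} M.~Z. Guo, G.~C. Papanicolaou, and S.~R.~S. Varadhan. Nonlinear diffusion limit for a system with
nearest neighbor interactions. {\em Comm. Math. Phys.}, 118:31--59, 1988.

\bibitem{GPS} P.~Gwiazda, B.~Perthame, and A.~\'Swierczewska-Gwiazda. A two-species hyperbolic-parabolic model
of tissue growth. {\em Comm. Partial Differential Equations}, 44:1605--1618, 2019.

\bibitem{Jacobs} M.~Jacobs. Lagrangian solutions to the porous media equation and reaction diffusion systems.
arXiv:2208.01792.

\bibitem{LP} L.~Levine and Y.~Peres. Scaling limits for internal aggregation models with multiple sources.
{\em J. Anal. Math.}, 111:151--219, 2010.

\bibitem{Liggett} T.~M. Liggett. Long range exclusion processes. {\em Ann. Probab.}, 8:861--889, 1980.

\bibitem{LX} J.-G. Liu and X.~Xu. Existence and incompressible limit of a tissue growth model with autophagy.
{\em SIAM J. Math. Anal.}, 53:5215--5242, 2021.

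\bibitem{LMP} T.~Lorenzi, P.~J. Murray, and M.~Ptashnyk. From individual-based mechanical models of
multicellular systems to free-boundary problems. arXiv:1903.06590.

\bibitem{MM} S.~Makida and H.~Murakawa. Existence of weak solutions to a two-component cross-diffusion system
with a common pressure, nonlocal interactions, and growth. arXiv:2612.28232.

\bibitem{MP} S.~Motsch and D.~Peurichard. From short-range repulsion to Hele-Shaw problem in a model of tumor
growth. {\em J. Math. Biol.}, 76:205--234, 2018.

\bibitem{Oel} K.~Oelschl\"ager. Large systems of interacting particles and the porous medium equation.
{\em J. Differential Equations}, 88:294--346, 1990.

\bibitem{PQV} B.~Perthame, F.~Quir\'os, and J.~L. V\'azquez. The Hele-Shaw asymptotics for mechanical models of
tumor growth. {\em Arch. Ration. Mech. Anal.}, 212:93--127, 2014.

\bibitem{Quastel} J.~Quastel. Diffusion of color in the simple exclusion process. {\em Comm. Pure Appl. Math.},
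45:623--679, 1992.

\bibitem{SS} E.~Sandier and S.~Serfaty. Gamma-convergence of gradient flows with applications to
Ginzburg--Landau. {\em Comm. Pure Appl. Math.}, 57:1627--1672, 2004.

\bibitem{Yud} V.~I. Yudovich. Non-stationary flows of an ideal incompressible fluid.
{\em Zh. Vychisl. Mat. i Mat. Fiz.}, 3:1032--1066, 1963.

\end{thebibliography}

\end{document}
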